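# Expander Decomposition in Nearly Logarithmic Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every graph can be partitioned into induced expanders so that only a small fraction of its $m$ edges run between different parts. The known constructions cut the graph recursively, and their direct space-bounded simulations need $\Omega(\log^2 m)$ bits of memory. We give a deterministic algorithm that needs nearly logarithmic space. For any fixed fraction of cut edges, it attains conductance $\exp(-O((\log\log m)^2))$ in space $O(\log m\,(\log\log m)^3)$. For every fixed $\eta>0$, it also attains conductance $1/\mathrm{polylog}\,m$ in space $O(\log^{1+\eta}m)$.

## 1 Introduction

We study the space complexity of the following problem. Given a graph $G=(V,E)$ and $\varepsilon>0$, find a partition of $V$ that cuts at most $\varepsilon|E|$ edges and whose every part $A$ satisfies

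$$
e(S,A\setminus S)\ \ge\ \phi\,\mathrm{vol}(S)\qquad\text{for all } S\subseteq A \text{ with } \mathrm{vol}(S)\le \tfrac12\mathrm{vol}(A). \tag{ED}
$$

Such a partition is an $(\varepsilon,\phi)$-*expander decomposition*. The setting is as follows:

▷ $G$ is undirected and has $m\ge2$ edges. It may have parallel edges, but no loops or isolated vertices.

▷ $e(S,S')$ counts the edges between $S$ and $S'$, and $\mathrm{vol}(S)$ is the sum of the degrees $d_v$ over $v\in S$.

▷ $1/\varepsilon$ is a positive integer.

▷ The input is read-only, the output is write-only, and we count the bits on the work tape.

Degrees are measured in $G$. Hence (ED) implies that each induced subgraph $G[A]$ has conductance at least $\phi$.

Our contributions are the following:

▷ We solve (ED) deterministically in space $\log m\cdot\mathrm{poly}(\log\log m)$ for $\varepsilon\ge1/\mathrm{polylog}\,m$, with $\phi=\exp(-O((\log\log m)^2))$. We know of no earlier algorithm, even a randomized one, that attains $\phi=m^{-o(1)}$ in space $o(\log^2m)$.

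▷ We prove a trade-off between space and conductance. It gives $\phi=1/\mathrm{polylog}\,m$ with any space exponent greater than one.

▷ We show that if random walks mix from most vertices of a cluster, then one sublevel set of a hitting time is a large induced expander. This replaces iterative trimming.

### 1.1 Motivation: Graph Algorithms in Small Space

Undirected connectivity is in logarithmic space [20]. Laplacian systems and undirected random walk probabilities can be approximated in nearly logarithmic space [1, 16]. In the design of fast graph algorithms, expander decomposition is as basic a tool as these, but two obstacles stand in the way of computing it in small space.

The first is recursion. An algorithm that cannot store a partition must recompute it, and each adaptive level then costs $\Omega(\log m)$ bits. Even perfectly balanced bisections can take $\Omega(\log m)$ levels.

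The second is that (ED) must hold for every set $S$, however small. Removing the poorly connected vertices of a cluster can leave other vertices poorly connected, and following this cascade takes further adaptive levels.

We address the first obstacle by splitting a cluster into many pieces at once, using walks of increasing length. We address the second by constructing a set in which no cascade starts.

### 1.2 Notation and Preliminaries

Let $N=2m$, $L=\ln N$ and $\pi(v)=d_v/N$. Note that $|V|\le N$ and $L\ge1$. We write $\pi_C$ for $\pi$ conditioned on $C$. Entropy $H$, mutual information $I$ and relative entropy $\mathrm{KL}$ use natural logarithms.

**Confined walk.** Let $\mathcal P$ be a partition of $V$, and let $C(u)$ be the part that contains $u$. The walk $W=W_{\mathcal P}$ stays put with probability $1/2$. Otherwise it picks a uniformly random incident edge. It traverses this edge if both ends lie in the same part, and stays put if they do not.

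The walk is reversible with respect to $\pi$, and its spectrum lies in $[0,1]$. We write $W^t_u$ for the distribution $W^t(u,\cdot)$. Unless a starting vertex is specified, $v_0,v_1,\dots$ denotes the walk with $v_0\sim\pi$. At each step, this stationary walk traverses any given uncut edge with probability $1/N$.

**Mixing gap.** Define

$$
H(\mathcal P)=\sum_{C\in\mathcal P}\pi(C)\ln\frac1{\pi(C)},\qquad I_t(\mathcal P)=I(v_0;v_t)=\sum_u\pi(u)\,\mathrm{KL}(W^t_u\,\|\,\pi).
$$

Their difference measures how far the walk is from mixing within the parts:

$$
\Delta_t(\mathcal P):=I_t(\mathcal P)-H(\mathcal P)=\sum_u\pi(u)\,\mathrm{KL}(W^t_u\,\|\,\pi_{C(u)})\ \in[0,L]. \tag{1}
$$

These quantities appear only in the analysis.

## 2 Random Walk Refinement

The algorithm uses two subroutines.

**Refine$(\mathcal P,s)$.** Each vertex $u$ draws a label from approximately $W_u^s$. The draws share their randomness, so vertices with similar distributions tend to receive the same label. Precisely, let $Q=sN$ and

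$$
X_u=\{(x,j): x\in V,\ 1\le j\le\lfloor Q\,W^s(u,x)\rfloor\}.
$$

Draw one hash function $h$ on $V\times[Q]$ from the min-wise family of Appendix A, with error $1/s$. The label $c(u)$ is the first coordinate of the element of $X_u$ that minimizes $h$, with ties broken in a fixed order. Return the partition into label classes. It refines $\mathcal P$, because $c(u)\in C(u)$.

**Extract$(\mathcal P,t)$.** Let $r=2t$. Define a bad set $B$ and a core $T$ by

$$
B=\{v:\|W_v^r-\pi_{C(v)}\|_{\mathrm{TV}}>\tfrac18\},\qquad
T=\{v:\Pr\nolimits_v[\{v_0,\dots,v_r\}\cap B\ne\emptyset]\le\tfrac18\}.
$$

Let $\tau=\inf\{i\ge0:v_i\in T\}$ and $f(v)=\mathbb E_v\min(\tau,2r)$. For each part $C$ with $\pi_C(T)\ge3/4$, output

$$
A_C=\{v\in C: f(v)\le 3r/2\}.
$$

Output every remaining vertex as a singleton.

> **Algorithm 1: Random walk refinement**
>
> **Input:** $G$, a power of two $\ell$, and an integer $1\le k\le\log_2\ell$
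>
> $b=2^{\lceil(\log_2\ell)/k\rceil}$, $\ t_0=1$, $\ \mathcal P_0=\{V\}$
>
> **for** $j=1,\dots,3k$ **do**
>
> $\qquad t_j=\ell^{16}\,t_{j-1}$
>
> $\qquad$ draw $i_j$ uniformly from $\{0,\dots,b-1\}$
>
> $\qquad$ obtain $\mathcal P_j$ from $\mathcal P_{j-1}$ by $i_j$ successive calls of Refine$(\cdot,t_j)$, with independent hash functions
>
> **end for**
>
> **return** Extract$(\mathcal P_{3k},t_{3k})$

The schedule works because two time scales interact. A refinement at time $t_j$ raises $H(\mathcal P)$ by about $\Delta_{t_j}(\mathcal P)$ or more in expectation. It rarely interrupts a walk of the much shorter length $t_{j-1}$, so the upper bound $H(\mathcal P)\le I_{t_{j-1}}(\mathcal P)$ barely moves. The gaps at time $t_j$ over $b$ refinements therefore sum to at most roughly the initial gap at time $t_{j-1}$. Each stage thus divides the gap by $b$.

The algorithm uses few random bits. Its deterministic version tries all of their values and returns the first partition that cuts at most $\varepsilon m$ edges.

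**Theorem 1 (Space versus conductance).** *Let $\ell$ be the least power of two with $\ell\ge1024\lceil\log_2(2m)\rceil/\varepsilon$, and let $1\le k\le\log_2\ell$ be an integer. An $(\varepsilon,\phi)$-expander decomposition with*

$$
\phi=\tfrac1{80}\,\ell^{-96k}
$$

*can be computed deterministically in space $O(k^2\,\ell^{1/k}\log\ell\,\log m)$.*

*Proof sketch.* There are four steps:

(i) Show that $W^s_{v_i}$ changes little along an entire short walk (Lemmas 3 and 4).

(ii) Bound the effect of one refinement on $H$ and $I_t$ (Lemma 5).

(iii) Deduce that each stage contracts the gap (Lemma 6).

(iv) Show that Extract always returns expanders, and that it cuts few edges when the gap is small (Lemmas 7 and 8).

Appendix D combines these steps and accounts for the space. $\square$

Taking $k=\log_2\ell$, or a sufficiently large constant $k$, gives the two main cases.

**Corollary 2.** *Let $\varepsilon\ge1/\mathrm{polylog}\,m$. An $(\varepsilon,\phi)$-expander decomposition can be computed deterministically*

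*(a) with $\phi=\exp(-O((\log\log m)^2))$ in space $O(\log m\,(\log\log m)^3)$;*

*(b) with $\phi=1/\mathrm{polylog}\,m$ in space $O(\log^{1+\eta}m)$, for any fixed $\eta>0$. The exponent in $\phi$ depends on $\eta$.*

**Remark (Balanced cuts).** If no part has more than $2/3$ of the volume, then a single part or a prefix of the list of parts has between $1/3$ and $2/3$ of it. In the same space, we therefore find either a balanced cut with at most $\varepsilon m$ edges or an induced expander containing more than $2/3$ of the volume.

**Remark (Running time).** The randomized algorithm runs in polynomial time if it stores its intermediate results. The deterministic algorithms of Corollary 2 run in quasi-polynomial time. We have not optimized the constants.

## 3 Related Works

Expander decompositions go back to Goldreich and Ron [9] and to Kannan, Vempala and Vetta [13], who analyzed recursive spectral cutting. Spielman and Teng [23] obtained nearly linear time for a weaker notion, in which each part need only be contained in an expander. Saranurak and Wang [21] achieved (ED) in randomized nearly linear time for $\phi=1/\mathrm{polylog}\,m$, using flow-based trimming. Chuzhoy et al. [7] gave a deterministic almost linear time algorithm with $\phi=m^{-o(1)}$. All of these algorithms store the evolving partition.

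Chang and Saranurak [5] gave deterministic distributed algorithms. Chen, Meierhans, Probst Gutenberg and Saranurak [6] gave a randomized parallel algorithm of polylogarithmic depth for $\phi=1/\mathrm{polylog}\,m$. Since depth can be converted into space [3], this is the closest earlier result that we know. It yields polylogarithmic space when the random bits can be reread, but its logarithmically many recursion levels keep that simulation above $\log^2m$.

Work on small space has addressed connectivity [20], Laplacian systems [16], walk probabilities [1] and spectral sparsification [8]. These results do not construct decompositions.

| Algorithm | Conductance | Deterministic | Space |
|---|---|---|---|
| Recursive spectral cuts [13] | $1/\mathrm{polylog}\,m$ | Yes | $\mathrm{poly}(m)$ |
| [21] | $1/\mathrm{polylog}\,m$ | No | $m\,\mathrm{polylog}\,m$ |
| [7] | $m^{-o(1)}$ | Yes | $m^{1+o(1)}$ |
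| [6] with [3] | $1/\mathrm{polylog}\,m$ | No | $\mathrm{polylog}\,m$ |
| **Corollary 2(a)** | $\exp(-O((\log\log m)^2))$ | Yes | $O(\log m\,(\log\log m)^3)$ |
| **Corollary 2(b)** | $1/\mathrm{polylog}\,m$ | Yes | $O(\log^{1+\eta}m)$ |

*Table 1: Algorithms for (ED) with fixed $\varepsilon$. The earlier space bounds are those implied by the time or depth bounds.*

Several ingredients of our proof are known. Comparing walks from neighboring vertices through entropy increments comes from Kaimanovich and Vershik [12] and Benjamini et al. [2]. Lemma 3 is the forward and backward martingale argument of Lyons and Zheng, used for Markov type by Naor et al. [18]. Correlated sampling is due to Broder [4] and Kleinberg and Tardos [15], and Kindler et al. [14] used it to build partitions with small boundary. Stopping an entropy increment argument at a random step is familiar from global correlation rounding [19]. Schedules of conductance parameters appear in the decompositions of Nanongkai and Saranurak [17] and Wulff-Nilsen [24].

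To our knowledge, the contraction between time scales in Lemma 6 and the extraction in Lemma 7 are new.

## 4 Conclusions

We showed that decompositions into induced expanders can be computed deterministically in nearly logarithmic space, with no assumption on the degrees. Our trade-off does not give conductance $1/\mathrm{polylog}\,m$ and space $\log m\cdot\mathrm{poly}(\log\log m)$ simultaneously. This remains open, as does reaching space $O(\log m)$ with conductance $m^{-o(1)}$.

## Appendix A: A Review of Standard Tools

**Information inequalities.** For probability distributions $\mu$ and $\nu$,

$$
2\|\mu-\nu\|_{\mathrm{TV}}^2\le \mathrm{KL}(\mu\|\nu),\qquad \sum_x\big(\sqrt{\mu(x)}-\sqrt{\nu(x)}\big)^2\le\mathrm{KL}(\mu\|\nu). \tag{2}
$$

The binary entropy of $\rho$ is at most $2\sqrt\rho$. Hence, for $V$-valued random variables with $\Pr[Y\ne Y']\le\rho\le1$, Fano's inequality gives

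$$
H(Y\mid Y')\le\rho L+2\sqrt\rho\le3L\sqrt\rho. \tag{3}
$$

**Min-wise hashing.** Indyk [11] proved that there are absolute constants $c_1,c_2$ with the following property. Let $0<\theta\le1/2$, and let $h:[p]\to[p]$ be drawn from a $\lceil c_1\log(1/\theta)\rceil$-wise independent family. For every $X\subseteq[p]$ with $|X|\le\theta p/c_2$ and every $y\in X$,

$$
\Pr[y\text{ is the unique minimizer of }h\text{ on }X]\ \ge\ \frac{1-\theta}{|X|}. \tag{4}
$$

In Refine we set $\theta=1/s$, let $p$ be the least prime above $c_2s|V|Q$, and take $h$ to be a random polynomial of degree $O(\log s)$ modulo $p$. Then (4) holds for all $X\subseteq V\times[Q]$. If $s\le N$, the description of $h$ has $O(\log s\log N)$ bits.

**Space-bounded computation.** Iterated addition, iterated multiplication and division of binary integers are computable in logarithmic space [10]. A composition of $q$ logspace maps from a fixed finite list is computable in space $O(q\log N)$, provided that all intermediate strings have length at most a fixed polynomial in $N$. To do so, one recomputes each intermediate bit when it is requested.

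## Appendix B: Analysis of Refinement

We first bound the fluctuation of a function along a whole trajectory. For $\psi:V\to\mathbb R$, let

$$
\sigma^2(\psi)=\mathbb E\big(\psi(v_1)-W\psi(v_0)\big)^2=\langle\psi,(\mathrm{Id}-W^2)\psi\rangle_\pi .
$$

**Lemma 3.** *For every $\psi$ and $t\ge1$,*

$$
\mathbb E\max_{0\le j\le t}\big(\psi(v_j)-\psi(v_0)\big)^2\le36\,t\,\sigma^2(\psi).
$$

*Proof.* Let $g=(\mathrm{Id}+W)^{-1}\psi$. The spectrum of $W$ lies in $[0,1]$, so $\sigma(g)\le\sigma(\psi)$. Define

$$
D_i=g(v_i)-Wg(v_{i-1}),\qquad D_i'=g(v_{i-1})-Wg(v_i).
$$

Then $D_i-D_i'=\psi(v_i)-\psi(v_{i-1})$. The variables $D_1,\dots,D_t$ are martingale differences. By reversibility, so are $D'_t,\dots,D'_1$. Each has second moment $\sigma^2(g)$.

By Doob's $L^2$ inequality, both $\max_j|\sum_{i\le j}D_i|$ and $\max_j|\sum_{j<i\le t}D'_i|$ have $L^2$ norm at most $2\sqrt t\,\sigma(g)$. Each sum $\sum_{i\le j}D'_i$ is a difference of two sums of the second kind. Hence $\max_j|\psi(v_j)-\psi(v_0)|$ has $L^2$ norm at most $6\sqrt t\,\sigma(\psi)$. $\square$

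**Lemma 4.** *If $t\ge1$ and $tL\le s$, then*

$$
\mathbb E\sum_{x\in V}\max_{0\le j\le t}\big|W^s(v_j,x)-W^s(v_0,x)\big|\le48\sqrt{tL/s}.
$$

*Proof.* For $a\ge0$, stationarity and the Markov property give

$$
I_a-I_{a+1}=I(v_1;v_{a+1}\mid v_0)=\mathbb E\,\mathrm{KL}(W^a_{v_1}\,\|\,W^{a+1}_{v_0}).
$$

By data processing, the middle expression is nonincreasing in $a$. These differences sum to at most $I_0\le L$, so $I_s-I_{s+1}\le L/s$.

Let $\psi_x(u)=\sqrt{W^s(u,x)}$. Conditional expectation minimizes mean squared error. Together with (2), this yields

$$
\sum_x\sigma^2(\psi_x)\le\mathbb E\sum_x\Big(\sqrt{W^s(v_1,x)}-\sqrt{W^{s+1}(v_0,x)}\Big)^2\le I_s-I_{s+1}\le L/s.
$$

Put $z(x)=\max_{j\le t}|\psi_x(v_j)-\psi_x(v_0)|$. Lemma 3 gives $\mathbb E\|z\|_2^2\le36tL/s$. Moreover,

$$
|W^s(v_j,x)-W^s(v_0,x)|\le z(x)\big(2\psi_x(v_0)+z(x)\big).
$$

Since $\sum_x\psi_x(v_0)^2=1$, the sum in the lemma is at most $2\|z\|_2+\|z\|_2^2$ by Cauchy–Schwarz. Its expectation is at most $12\sqrt{tL/s}+36tL/s\le48\sqrt{tL/s}$. $\square$

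**Lemma 5 (One refinement).** *Let $t\ge1$ and $tL\le s\le N$. Fix $\mathcal P$, and let $\mathcal P'=\mathrm{Refine}(\mathcal P,s)$. Then:*

*(a) the expected number of newly cut edges is at most $200N\sqrt{L/s}$;*

*(b) $\mathbb E\,I_t(\mathcal P')\le I_t(\mathcal P)+43L\,(tL/s)^{1/4}$;*

*(c) $\mathbb E\,H(\mathcal P')\ge I_s(\mathcal P)-6L/s$.*

*Proof.* We have $s\ge2$. Since $|V|\le Q/s$, we also have $(1-1/s)Q\le|X_u|\le Q$ for every $u$.

Fix a trajectory $v_0,\dots,v_t$ of $W_{\mathcal P}$. Let $Z$ be the sum inside the expectation in Lemma 4, and put $X=\bigcup_jX_{v_j}$ and $Y=\bigcap_jX_{v_j}$. Then

$$
|X|\ge Q/2,\qquad |X\setminus Y|\le2QZ+|V|.
$$

If $h$ has a unique minimizer on $X$ and it lies in $Y$, then the whole trajectory receives one label. By (4), this fails with probability at most

$$
\frac1s+\frac{|X\setminus Y|}{|X|}\le4Z+\frac3s .
$$

Given $h$, let $\rho_t$ be the probability that the stationary trajectory meets more than one part of $\mathcal P'$. By Lemma 4,

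$$
\mathbb E\rho_t\le192\sqrt{tL/s}+3/s\le200\sqrt{tL/s}. \tag{5}
$$

(a) The number of newly cut edges equals $N\rho_1$. Apply (5) with $t=1$.

(b) Fix $h$. Run the walks $(v_j)$ of $\mathcal P$ and $(v_j')$ of $\mathcal P'$ from the same stationary start, using the same random choices until they separate. They can separate only when the first walk moves between two parts of $\mathcal P'$. Thus $\Pr[v_t\ne v_t']\le\rho_t$. Both endpoints have law $\pi$, so (3) gives

$$
I_t(\mathcal P')-I_t(\mathcal P)=H(v_t\mid v_0)-H(v_t'\mid v_0)\le H(v_t\mid v_t')\le3L\sqrt{\rho_t}.
$$

Take expectations and use Jensen's inequality, (5), and $3\sqrt{200}<43$.

(c) Let $g_u(x)=\ln(W^s(u,x)/\pi(x))$, and let $C'_x$ be the class with label $x$. For fixed $h$, Jensen's inequality and reversibility give

$$
\begin{aligned}
\sum_u\pi(u)g_u(c(u))-H(\mathcal P')
&=\sum_u\pi(u)\ln\frac{W^s(u,c(u))\,\pi(C'_{c(u)})}{\pi(c(u))}\\
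&\le\ln\sum_x\pi(C_x')\sum_{u\in C_x'}W^s(x,u)\ \le\ 0.
\end{aligned}\tag{6}
$$

We next compare the law of $c(u)$ with $W_u^s$. Define

$$
\mu_u(x)=(1-1/s)\,\frac{\lfloor QW^s(u,x)\rfloor}{Q}.
$$

This measure is dominated by $W^s_u$. By (4), it is also dominated by the law of $c(u)$. Its mass is at least $(1-1/s)^2\ge1-2/s$.

We have $g_u\le L$ everywhere, and $g_u(x)\ge-\ln Q\ge-2L$ for every possible label $x$. Therefore

$$
\mathbb E\,g_u(c(u))\ \ge\ \sum_x\mu_u(x)g_u(x)-\frac{4L}s\ \ge\ \mathrm{KL}(W_u^s\,\|\,\pi)-\frac{6L}s .
$$

Average over $u\sim\pi$ and apply (6). $\square$

**Lemma 6 (One stage).** *Let $t\ge1$ and $tL\le s\le N$. Fix $\mathcal Q_0$, and let $\mathcal Q_{i+1}=\mathrm{Refine}(\mathcal Q_i,s)$ with independent hash functions. For every integer $b\ge1$,*

$$
\frac1b\sum_{i=0}^{b-1}\mathbb E\,\Delta_s(\mathcal Q_i)\le\frac{\Delta_t(\mathcal Q_0)}b+49L\,(tL/s)^{1/4}.
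$$

*Proof.* By Lemma 5(c) and (1),

$$
\mathbb E\,\Delta_s(\mathcal Q_i)\le\mathbb E\,H(\mathcal Q_{i+1})-\mathbb E\,H(\mathcal Q_i)+6L/s.
$$

The sum over $i<b$ is therefore at most $\mathbb E\,H(\mathcal Q_b)-H(\mathcal Q_0)+6bL/s$. By (1) and $b$ applications of Lemma 5(b),

$$
\mathbb E\,H(\mathcal Q_b)\le\mathbb E\,I_t(\mathcal Q_b)\le I_t(\mathcal Q_0)+43bL\,(tL/s)^{1/4}.
$$

Combine these bounds, divide by $b$, and use $1/s\le(tL/s)^{1/4}$. $\square$

## Appendix C: Analysis of Extraction

The expansion guarantee needs no assumption on the input partition.

**Lemma 7 (Expansion).** *For every $\mathcal P$ and $t\ge1$, each part returned by $\mathrm{Extract}(\mathcal P,t)$ satisfies (ED) with $\phi=1/(80t^2)$.*

*Proof.* Singletons satisfy (ED) trivially. Let $C$ be a part with $\pi_C(T)\ge3/4$, and write $A=A_C$.

If $v\in C\setminus B$, then $\Pr_v[v_r\in T]\ge\frac34-\frac18\ge\frac12$. Hence $f(v)\le3r/2$, and so

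$$
C\setminus B\subseteq A. \tag{7}
$$

Fix $S\subseteq A$ with $\mathrm{vol}(S)\le\mathrm{vol}(A)/2$, and put $\partial=e(S,A\setminus S)$. We bound the volumes of $S\cap T$ and $S\setminus T$ separately.

*Vertices in the core.* Let $v\in S\cap T$. With probability at least $7/8$, the walk from $v$ avoids $B$ through time $r$. By (7), it then stays in $A$.

The definition of $T$ also implies $v\notin B$. Thus the walk ends in $S$ with probability at most $\pi_C(S)+\frac18\le\frac58$. It follows that, with probability at least $1/4$, the walk traverses an edge between $S$ and $A\setminus S$.

The stationary walk makes $r\partial/N$ such traversals in expectation. Hence $\pi(S\cap T)/4\le r\partial/N$, that is,

$$
\mathrm{vol}(S\cap T)\le4r\,\partial. \tag{8}
$$

*Vertices outside the core.* Let $v\in A\setminus T$. The Markov property gives $Wf(v)=\mathbb E_v\min(\tau-1,2r)$. Therefore

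$$
f(v)-Wf(v)=\Pr\nolimits_v[\tau\le2r]\ge1-\frac{f(v)}{2r}\ge\frac14 .
$$

On the other hand, counting parallel edges separately,

$$
f(v)-Wf(v)=\frac1{2d_v}\sum_{vu\in E,\ u\in C}\big(f(v)-f(u)\big).
$$

The terms with $u\in C\setminus A$ are negative, because $A$ is a sublevel set of $f$. Dropping them gives

$$
\frac{d_v}2\le\sum_{vu\in E,\ u\in A}\big(f(v)-f(u)\big).
$$

Sum this inequality over $v\in S':=S\setminus T$. Edges inside $S'$ cancel, and $0\le f\le2r$. Thus

$$
\tfrac12\mathrm{vol}(S')\le2r\,e(S',A\setminus S')\le2r\big(\partial+\mathrm{vol}(S\cap T)\big).
$$

Together with (8) and $r\ge2$, this yields

$$
\mathrm{vol}(S)\le(8r+16r^2)\,\partial\le20r^2\,\partial=80t^2\,\partial.\qquad\square
$$

**Lemma 8 (Loss).** *$\mathrm{Extract}(\mathcal P,t)$ cuts at most $1024\,m\sqrt{\Delta_t(\mathcal P)/2}$ edges beyond those cut by $\mathcal P$.*

*Proof.* Let $\xi=\sqrt{\Delta_t(\mathcal P)/2}$ and $\delta_a(v)=\|W^a_v-\pi_{C(v)}\|_{\mathrm{TV}}$. By (1), (2) and Jensen's inequality, $\sum_v\pi(v)\delta_t(v)\le\xi$.

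For $0\le i\le t$, put $Y_i=\delta_{2t-i}(v_i)$. The walk never changes parts, and for $i<t$,

$$
W_{v_i}^{2t-i}=\mathbb E\big[W_{v_{i+1}}^{2t-i-1}\,\big|\, v_0,\dots,v_i\big].
$$

By convexity of the norm, $(Y_i)$ is a nonnegative submartingale, and $\mathbb EY_t\le\xi$.

Since $\delta_a$ is nonincreasing in $a$, the event $v_i\in B$ implies $Y_i>1/8$. By Doob's maximal inequality, the stationary walk visits $B$ during times $0,\dots,t$ with probability at most $8\xi$. By stationarity, the probability for times $0,\dots,r$ is at most $16\xi$. Markov's inequality now gives

$$
\pi(V\setminus T)\le128\,\xi .
$$

If $\pi_C(T)\ge3/4$, then $C\setminus A_C\subseteq C\setminus T$, because $f=0$ on $T$. Otherwise $\pi(C)\le4\pi(C\setminus T)$. The vertices outside the sets $A_C$ therefore have total volume at most $512\,\xi N=1024\,\xi m$. Every additional cut edge is incident to one of them. $\square$

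## Appendix D: Proof of Theorem 1

Let $t=t_{3k}=\ell^{48k}$, so that $\phi=1/(80t^2)$.

If $t>N$, output the connected components of $G$. They cut no edges and satisfy (ED) with conductance $1/m\ge\phi$. Savitch's algorithm [22] finds them in space $O(\log^2N)=O(\log t\log N)$, which is within the stated bound.

Assume from now on that $t\le N$, and consider Algorithm 1. The parameters satisfy

$$
L\le\ell,\qquad \ell\ge2048/\varepsilon,\qquad 2\le b\le\ell,\qquad \ell^{1/k}\le b\le2\ell^{1/k}.
$$

**Conductance.** By Lemma 7, the output satisfies (ED) for every value of the random choices.

**Cut edges.** Let $\mathcal E_j=\mathbb E\,\Delta_{t_j}(\mathcal P_j)$. Apply Lemma 6 conditionally on $\mathcal P_{j-1}$, with short time $t_{j-1}$ and long time $t_j$. This gives

$$
\mathcal E_j\le\frac{\mathcal E_{j-1}}b+49\,\ell^{-11/4}\le\frac{\mathcal E_{j-1}}b+\frac1{2\ell^2}.
$$

Since $\mathcal E_0\le L$, $b\ge2$ and $b^{3k}\ge\ell^3$, we obtain

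$$
\mathcal E_{3k}\le\frac L{\ell^3}+\frac1{\ell^2}\le\frac2{\ell^2}.
$$

By Lemma 8 and Jensen's inequality, Extract cuts at most $1024\,m/\ell$ additional edges in expectation.

There are at most $3kb\le3\ell^2$ calls of Refine, each with $s\ge\ell^{16}$. By Lemma 5(a), the expected number of edges that they cut is at most

$$
3\ell^2\cdot400\,m\,\ell^{-7}\le m/\ell .
$$

The expected total is at most $1025\,m/\ell\le\varepsilon m$. Hence some value of the random choices gives an $(\varepsilon,\phi)$-expander decomposition.

**Space.** The random choices consist of the counts $i_j$ and at most $3kb$ hash functions. They occupy $O(kb\log t\log N)$ bits, which we keep on the work tape.

Fix these choices. All arithmetic can be done exactly. The entries of $W$ have common denominator $2\prod_vd_v$. We need powers only up to $4t\le4N$, so every matrix has a description whose length is at most a fixed polynomial in $N$. Bit lengths do not accumulate between calls, because each call returns only a partition.

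A call of Refine computes $W^s$ by $\log_2s$ squarings, each a logspace map. One more logspace map evaluates the hash function and outputs the labels.

For Extract, write $W[U]$ for the principal submatrix of $W$ on $U$. The set $B$ is determined by $W^r$. On $V\setminus B$, the probability of avoiding $B$ through time $r$ is $W[V\setminus B]^r\mathbf1$, and this determines $T$. Finally, $f=0$ on $T$, while on $V\setminus T$,

$$
f=\sum_{i=0}^{2r-1}M^i\mathbf1,\qquad M=W[V\setminus T].
$$

The pair $(M^a,\sum_{i<a}M^i)$ determines the corresponding pair for $2a$ in logarithmic space. Since $r$ is a power of two, Extract is also a composition of $O(\log t)$ logspace maps.

The whole algorithm, followed by a count of the cut edges, is thus a composition of $O(kb\log t)$ logspace maps. We enumerate the random choices, reusing the same space, until the count is at most $\varepsilon m$. We then output the corresponding partition. The total space is

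$$
O(kb\log t\log N)=O\big(k^2\,\ell^{1/k}\log\ell\,\log m\big).\qquad\square
$$
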